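\documentclass{article}
\usepackage{amsmath, amsthm, amssymb, thm-restate}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{openproblem}{Open Problem}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\ham}{ham}

\title{Embedding Unions of Metric Spaces into $\ell_p$:\\ Counterexamples for All Finite $p\neq 2$ via Capped Gluing}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

If a metric space is covered by two Euclidean subsets, then the whole space embeds into Euclidean space with constant distortion. Makarychev and Makarychev, who proved this in 2016, conjectured that it fails in $\ell_p$ for every $p\notin\{2,\infty\}$. To our knowledge, no published example needs distortion larger than $3$.

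We prove their conjecture. For every $1<p<\infty$ with $p\ne2$, we construct $N$-point metric spaces that are unions of two isometric subsets of $\ell_p$, and that need distortion $(\log N)^{\Omega_p(1)}$ in $\ell_p$. If the two pieces may be distorted by a constant, then enlarging the target does not help: no Banach space of nontrivial type, and so no uniformly convex space, contains all such unions with bounded distortion. Finally, we show that closure under unions characterizes Hilbert space: for $E$ of nontrivial type, $L_2(E)$ is closed under unions if and only if $E$ is isomorphic to a Hilbert space.

\tableofcontents

\section{Introduction}

Suppose a finite metric space is split into two pieces, each of which is a subset of $\ell_p$. Distances between the pieces are constrained only by the triangle inequality. The \emph{union problem} asks: {\em must the whole space embed into $\ell_p$ with distortion bounded independently of the number of points?}

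For $p=\infty$ the answer is yes, since $\ell_\infty$ contains every finite metric. For $p=2$, Makarychev and Makarychev \cite{MM16} gave a positive answer to this question of Naor. They asked about the other exponents, and conjectured a negative answer for every $p\notin\{2,\infty\}$ \cite[Question 5]{MM16}. The conjecture has resisted the natural attempts. Ostrovskii and Randrianantoanina \cite{OR21} showed that, under mild assumptions, the candidate counterexamples of Naor and Rabani \cite{NR17} do embed into $\ell_1$. The best lower bound we know of is the constant $3$, also from \cite{OR21}.

In this work, we prove the conjecture and give a general explanation for it. Our constructions resemble the way Charikar, Compton and Pabbaraju \cite{CCP23} handle \emph{capped} $\ell_1$ metrics. They build embeddings with two regimes. Coordinates are hashed into buckets, so that a sparse difference vector is seen one coordinate at a time, while a spread-out one fills every bucket and loses its identity. The threshold between the regimes is a cap, which they also allow to vary from point to point.

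We use two regimes to obstruct embeddings. We build pairs of $\ell_p$ metrics that agree up to a cap but have incompatible fine structure, and join them by bridges whose length is the cap. Each metric survives the gluing, and no single embedding can respect both fine structures. For $p<2$ the two metrics come directly from hashing, and one step of the lower bound resembles the other viewpoint of \cite{CCP23}, in which distances are disagreement probabilities of binary variables. For $p>2$ we get the two regimes from a different device, a shear of a product space.

\paragraph*{Related Work:}
The union problem has a positive answer for coarse embeddings into Hilbert space \cite{DG07} and for ultrametrics \cite{MN13}. Karamanlis and Kravaris \cite{KK26} study it for metric type and list further cases. Chakarov, Mahabadi, Makarychev and Vakilian \cite{CMMV26} recently treated unions of $k$ Euclidean pieces, and lowered the constant for two pieces below $4$.

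Joining two copies of a set that carry different metrics is the \emph{twisted union} of \cite{JLS86,NR17}. The proof in \cite{MM16} relies on Kirszbraun's extension theorem. Lipschitz extension is known to fail from $\ell_p$ to $\ell_2$ when $p<2$ \cite{JL84}, and from $\ell_2$ to $\ell_p$ when $p>2$ \cite{Nao01}, because of maps that are Lipschitz only at large scales. Our shears use maps of this kind. Such failures concern one prescribed map, whereas we must rule out every embedding, and this is what the shear accomplishes. Hashing coordinates for $\ell_1$ embeddings goes back to \cite{CS02}, and norms defined by sparse random variables go back to Rosenthal \cite{Ros70}.

\section{Overview of Results}

We write $c_W(X)$ for the least distortion of a metric space $X$ in a Banach space $W$, and $c_p(X)$ when $W=\ell_p$.

\subsection{Unions of Two $\ell_p$ Metrics}

Our main result has isometric pieces, as in the question of \cite{MM16}.

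\begin{restatable}[Unions of $\ell_p$ Metrics]{theorem}{thmmain}\label{thm:main}
For every $1<p<\infty$ with $p\neq2$, there is $c>0$ and there are arbitrarily large finite metric spaces $X=A\cup B$ such that $A$ and $B$ are isometric to subsets of $\ell_p$, and
\[ c_p(X)\ge(\log|X|)^{c}. \]
\end{restatable}

Bourgain's theorem \cite{Bou85} gives $c_p(X)=O(\log|X|)$, so the bound is optimal up to the value of $c$. The argument for $p<2$ also applies at $p=1$, so the conjecture holds in its full range. The two sides of $p=2$ need different constructions.

\emph{Shearing, for $p>2$.} Both pieces are products $Y\times Z$, where $Y$ is $\ell_p$-like and $Z$ is Euclidean. We bridge $(y,z)\in A$ to $(y+\Psi(z),z)\in B$. Changing one coordinate of $z$ is cheap in both pieces, yet it moves $\Psi(z)$ by a unit step. A walk that exploits this must pay for the bridges, so the metric contains no shortcut. But an embedding can be \emph{averaged} over $z$, and averaging divides the cost of a bridge among many coordinates. The averaged map then contracts unit steps in $Y$, which is impossible.

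\emph{Hashing, for $p<2$.} Hashing gives a subspace of $L_p$ whose norm is nearly Euclidean on spread-out vectors and very small on coordinate vectors. We glue two copies of it along a rotation. An embedding must then have a small gradient in two unrelated bases, and a Gaussian inequality shows that it contracts typical pairs.

\subsection{General Banach Spaces}

Say that $W$ has the \emph{union property} if for every $C$ there is $D$ such that $c_W(A),c_W(B)\le C$ implies $c_W(X)\le D$, for all finite metric spaces $X=A\cup B$. If we allow slightly distorted pieces, the shear defeats much larger targets than $\ell_p$. (Type and cotype are recalled in Section~\ref{sec:banach}.)

\begin{restatable}[No Target of Nontrivial Type]{theorem}{thmtype}\label{thm:type}
Let $1<p<\infty$ with $p\neq2$, and let $W$ be a Banach space of nontrivial type. For every $D\ge1$ there is a finite metric space $X=A\cup B$ with $c_p(A),c_p(B)\le3$ and $c_W(X)\ge D$.
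\end{restatable}

For example, the Schatten classes $S_p$ with $1<p<\infty$ and $p\neq2$ fail the union property, since they have nontrivial type and contain $\ell_p$. More generally:

\begin{corollary}\label{cor:exponents}
If $W$ has nontrivial type and the union property, then it has type $2-\eps$ and cotype $2+\eps$ for every $\eps\in(0,1)$.
\end{corollary}

For spaces of the form $L_2(E)=L_2([0,1];E)$ we can remove the $\eps$, which gives a converse to the theorem of \cite{MM16}.

\begin{restatable}[Unions Characterize Hilbert Space]{theorem}{thmhilbert}\label{thm:hilbert}
Let $E\ne\{0\}$ be a Banach space of nontrivial type. Then $L_2(E)$ has the union property if and only if $E$ is isomorphic to a Hilbert space.
\end{restatable}

\section{Preliminaries and Notation}

\subsection{Notation}
All spaces are real. We write $|x|_p$ for the $\ell_p$ norm of $x\in\R^n$, $e_i$ for the coordinate vectors, and $\one_S$ for the indicator vector of $S\subseteq[n]$. The notation $a\lesssim b$ hides an absolute constant. An embedding $\Phi$ of distortion $D$ is always scaled so that $d(x,x')\le\|\Phi(x)-\Phi(x')\|\le D\,d(x,x')$.

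Hilbert space embeds isometrically into $L_p$ through Gaussian variables, and hence so do $L_p(\ell_2)$ and finite $\ell_p$-sums of these spaces. Every finite subset of $L_p$ is isometric to a subset of some $\ell_p^k$ \cite{Bal90}. For finite metric spaces we therefore pass freely between $L_p$, $\ell_p$ and $\ell_p^k$.

\subsection{Type and Cotype}\label{sec:banach}
Let $\eps_1,\eps_2,\dots$ be independent uniform signs. For $x_1,\dots,x_n\in W$, put $\mathcal R=(\E\|\sum_i\eps_ix_i\|^2)^{1/2}$. The space $W$ has \emph{type} $s$ if $\mathcal R\le C(\sum_i\|x_i\|^s)^{1/s}$, and \emph{cotype} $q$ if $(\sum_i\|x_i\|^q)^{1/q}\le C\mathcal R$, with $C$ independent of $n$ and of the vectors. \emph{Nontrivial type} means type $s$ for some $s>1$. Uniformly convex spaces have nontrivial type, and $L_2(E)$ has it whenever $E$ does. Let $T_W(n)$ and $C_W(n)$ be the best constants for type $2$ and cotype $2$ when at most $n$ vectors are used.

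\begin{fact}\label{fact:banach}
Let $W$ be a Banach space of nontrivial type.
\begin{enumerate}
\item[(a)] \emph{\cite{Pis82}} There is $K_W<\infty$ such that for all $n$ and $G:\{-1,1\}^n\to W$, the vectors $\hat G_i=\E[\eps_iG(\eps)]$ satisfy $\E\|\sum_i\eps_i\hat G_i\|^2\le K_W^2\,\E\|G(\eps)\|^2$.
\item[(b)] \emph{\cite{MP76}} $W$ has cotype $q$ for some $q<\infty$. By H\"older's inequality, $C_W(n)=o(\sqrt n)$.
\item[(c)] \emph{\cite{MP76}} Suppose $\dim W=\infty$, and let $p$ be the supremum of the types of $W$ or the infimum of its cotypes. Then every $\ell_p^n$ embeds linearly into $W$ with distortion arbitrarily close to $1$.
\item[(d)] \emph{\cite{Kwa72}} If $T_W(n)$ and $C_W(n)$ are both bounded, then $W$ is isomorphic to a Hilbert space.
\end{enumerate}
\end{fact}

\subsection{Capped Gluing}
Let $(A,d_A)$ and $(B,d_B)$ be disjoint finite metric spaces. A \emph{bridge} is a triple $(a,b,r)$ with $a\in A$, $b\in B$ and $r>0$. Given a finite nonempty set of bridges, the \emph{glued space} is $X=A\cup B$ with the shortest-path metric $d$ generated by $d_A$, $d_B$ and an edge of length $r$ for each bridge. The next lemma is the usual fact behind twisted unions. The bridge lengths act as a cap on the disagreement between the two metrics.

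\begin{lemma}[Gluing preserves the pieces]\label{lem:glue}
Let $C\ge1$. Suppose that any two bridges $(a,b,r)$ and $(a',b',r')$ satisfy
\[ d_A(a,a')\le C\,d_B(b,b')+r+r'\qquad\text{and}\qquad d_B(b,b')\le C\,d_A(a,a')+r+r'. \]
Then $d_A/C\le d\le d_A$ on $A$, and $d_B/C\le d\le d_B$ on $B$.
\end{lemma}
\begin{proof}
A path between two points of $A$ consists of steps inside $A$ and excursions into $B$. An excursion that leaves along $(a,b,r)$ and returns along $(a',b',r')$ has length at least $r+d_B(b,b')+r'\ge d_A(a,a')/C$. The triangle inequality for $d_A$ gives $d\ge d_A/C$. The bound $d\le d_A$ is immediate, and $B$ is symmetric.
\end{proof}

\section{Sheared Products}\label{sec:shear}
We start with pieces of constant distortion, where the shear is easiest to see.

\subsection{Averaging Contracts a Sheared Product}
Call a norm on $\R^n$ \emph{sign-invariant} if it does not change when signs of coordinates are flipped. By convexity, such a norm is monotone in the absolute values of the coordinates.

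\begin{lemma}[Shear]\label{lem:shear}
Let $D\ge1$, $\lambda=1/(16D)$ and $r>0$. Let $\|\cdot\|_Y$ and $\|\cdot\|_Z$ be sign-invariant norms on $\R^n$ with
\begin{equation}\label{eq:regimes}
\|e_i\|_Z=\lambda\|e_i\|_Y\quad\text{for all }i,\qquad\quad \|\one_S\|_Y\le\|\one_S\|_Z+r\quad\text{for all }S\subseteq[n].
\end{equation}
Put $N(y,z)=(\|y\|_Y^2+\|z\|_Z^2)^{1/2}$. There is a finite metric space $X=A\cup B$ such that:
\begin{enumerate}
\item[(1)] $A$ and $B$ embed into $(\R^{2n},N)$ with distortion at most $2$.
\item[(2)] If $X$ embeds with distortion $D$ into a space $W$ of nontrivial type, then
\[ \Big(\sum_i\|e_i\|_Y^2\Big)^{1/2}\le16\,D\,K_W\,C_W(n)\,r. \]
\end{enumerate}
\end{lemma}
\begin{proof}
Let $\Delta=N(\one_{[n]},\one_{[n]})$, and fix an integer $m\ge8D\Delta/\min_i\|e_i\|_Y$. Take disjoint copies
\[ A=\{0,\dots,m\}^n\times\{0,1\}^n,\qquad B=\{0,\dots,m+1\}^n\times\{0,1\}^n, \]
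both with the metric given by $N$. Join each $(y,z)\in A$ to $(y+z,z)\in B$ by a bridge of length $r$.

For $u\in\R^n$ and $v\in\{-1,0,1\}^n$, sign-invariance and \eqref{eq:regimes} give
\[ N(u\pm v,v)\le N(u,v)+\|v\|_Y\le N(u,v)+\|v\|_Z+r\le2N(u,v)+r. \]
So Lemma~\ref{lem:glue} applies with $C=2$, which proves (1).

For (2), let $F_A$ and $F_B$ be the restrictions of the embedding to the two pieces. Let $z$ be uniform in $\{0,1\}^n$, and define
\begin{align*}
G(y,z)&=F_A(y,z)-F_B(y+z,z),\\
w_i(y)&=\E[G(y,z)\mid z_i=1]-\E[G(y,z)\mid z_i=0],\\
H_i(y)&=\E[F_B(y+z,z)\mid z_i=0].
\end{align*}
The bridges give $\|G\|\le Dr$. In terms of the signs $\eps_i=2z_i-1$ we have $w_i(y)=2\E[\eps_iG(y,z)]$. By Fact~\ref{fact:banach}(a) and the definition of $C_W(n)$, for every $y$,
\begin{equation}\label{eq:wupper}
\sum_i\|w_i(y)\|^2\le\big(2K_WC_W(n)Dr\big)^2.
\end{equation}

We now bound $w_i$ from below. Let $y\in\{0,\dots,m-1\}^n$. Flipping $z_i$ in the second argument of $F_A$ or $F_B$ changes the value by at most $D\|e_i\|_Z$. Hence the $F_A$ term contributes at most $D\|e_i\|_Z$ to $w_i(y)$, and $\E[F_B(y+z,z)\mid z_i=1]$ is within $D\|e_i\|_Z$ of $H_i(y+e_i)$. Therefore
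\begin{equation}\label{eq:wlower}
\|w_i(y)\|\ge\|H_i(y+e_i)-H_i(y)\|-2D\|e_i\|_Z.
\end{equation}
Also, $\|H_i(y)-F_B(y,0)\|\le D\Delta$ on all of $\{0,\dots,m\}^n$. Fix every coordinate except $y_i$, and let $y_i$ run from $0$ to $m$. The values of $F_B(\cdot,0)$ at the two ends are at distance at least $m\|e_i\|_Y/2$. So the $m$ steps of $H_i$ along this line have total length at least
\[ m\|e_i\|_Y/2-2D\Delta\ge m\|e_i\|_Y/4. \]
Averaging \eqref{eq:wlower} over a uniform $y\in\{0,\dots,m-1\}^n$ gives
\[ \E_y\|w_i(y)\|\ge\|e_i\|_Y/4-2D\lambda\|e_i\|_Y=\|e_i\|_Y/8. \]
Square this, apply Jensen's inequality, sum over $i$, and compare with \eqref{eq:wupper}.
\end{proof}

\subsection{Targets of Nontrivial Type}

\thmtype*
\begin{proof}
Let $s=\min(p,2)$, $t=\max(p,2)$ and $\lambda=1/(16D)$. Take $\|\cdot\|_Y=|\cdot|_t$ and $\|\cdot\|_Z=\lambda|\cdot|_s$. Since $s<t$, condition \eqref{eq:regimes} holds with
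\[ r=\sup_{j\ge1}\big(j^{1/t}-\lambda j^{1/s}\big)\in(0,\infty), \]
and this value does not depend on $n$. The norm $N$ is within a factor $\sqrt2$ of an $\ell_p$-sum of $\ell_p^n$ and $\ell_2^n$. So the pieces given by Lemma~\ref{lem:shear} have $c_p\le2\sqrt2<3$. An embedding of $X$ into $W$ with distortion $D$ would give $\sqrt n\le16DK_WC_W(n)r$. By Fact~\ref{fact:banach}(b), this fails for large $n$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:exponents}]
Finite-dimensional spaces have type $2$ and cotype $2$. If $\dim W=\infty$ and the conclusion fails, then Fact~\ref{fact:banach}(b) and (c) give $p\in(1,\infty)\setminus\{2\}$ such that $W$ contains every $\ell_p^n$ almost isometrically. The pieces in Theorem~\ref{thm:type} then have $c_W\le4$, while their unions have unbounded $c_W$.
\end{proof}

\section{Isometric Pieces}
We now prove Theorem~\ref{thm:main}. To make the pieces isometric we need Lemma~\ref{lem:glue} with $C=1$, so the two metrics may differ only by the cap.

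\subsection{Shearing a Torus: $p>2$}\label{sec:big}
The proof of Lemma~\ref{lem:shear} used very long lines in $Y$, and along such lines the shear changes distances by more than the bridges can absorb. We replace them by short cycles and make the shear sparse. The telescoping argument is then replaced by Naor's sharp form of the metric $X_p$ inequality of Naor and Schechtman \cite{NS16}.

\begin{fact}[\cite{Nao16}]\label{fact:xp}
For every $p\ge2$ there is $C_p\ge1$ with the following property. Let $k\in[n]$, let $m\ge\sqrt{n/k}$ be an integer, and let $H:\Z_{8m}^n\to L_p$. Then
\begin{multline*}
\big(\E\|H(y+4m\eps_S)-H(y)\|^p\big)^{1/p}\\
\le C_p\,m\Big(\frac kn\sum_{j=1}^n\E\|H(y+e_j)-H(y)\|^p+\Big(\frac kn\Big)^{p/2}\E\|H(y+\eps)-H(y)\|^p\Big)^{1/p}.
\end{multline*}
Here $y\in\Z_{8m}^n$, $\eps\in\{-1,1\}^n$ and the $k$-element set $S\subseteq[n]$ are uniform and independent, and $\eps_S=\sum_{j\in S}\eps_je_j$.
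\end{fact}

\subsubsection{The Construction}
Fix $p>2$ and $D\ge2$. Choose, in this order,
\[ \delta=\frac1{10C_pD},\quad m=\big\lceil\delta^{-\frac p{p-2}}\big\rceil,\quad\Lambda=3m\,\delta^{-1-\frac p2},\quad R=m^2\big\lceil(4D\Lambda)^p\big\rceil,\quad L=\big\lceil(\Lambda/\delta)^{\frac{2p}{p-2}}\big\rceil. \]
Put $n=LR$, $k=n/m^2$, $\tau=L^{1/p}$ and $\lambda=\Lambda\tau/\sqrt L$. The choices of $m$, $L$ and $R$ give
\begin{equation}\label{eq:params}
m^{2/p-1}\le\delta,\qquad\lambda\le\delta,\qquad mk^{1/p}\ge R^{1/p}\tau\ge4D\Lambda\tau.
\end{equation}

Let $Y=\Z_{8m}^n$, with coordinates indexed by pairs $(b,a)\in[L]\times[R]$. View $\Z_{8m}$ as a regular polygon on a circle of circumference $8m$, with chord length $\rho(t)=\frac{8m}\pi|\sin\frac{\pi t}{8m}|$. Then $\rho(\pm1)\le1$, $\rho(4m)\ge2m$ and $\rho\le3m$. Write $\|y\|_Y=(\sum_j\rho(y_j)^p)^{1/p}$.

Let $Z=\{0,\dots,R\}^L$, with the Euclidean metric $d_Z=\lambda\sqrt{\ham}$, where $\ham$ is Hamming distance. Its diameter is $\Lambda\tau$. The pieces $A$ and $B$ are two copies of $Y\times Z$ with the metric
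\[ \big(\|y-y'\|_Y^p+d_Z(z,z')^p\big)^{1/p}. \]
This is an $\ell_p$-sum of Euclidean metrics, so it is isometric to a subset of $\ell_p$.

Put $e_{b,0}=0$ and $\Psi(z)=\sum_{b=1}^Le_{b,z_b}$. Join each $(y,z)\in A$ to $(y+\Psi(z),z)\in B$ by a bridge of length $r=\delta\tau$, and call the glued space $X$.

\begin{claim}[No shortcuts]\label{claim:big-glue}
The metric of $X$ restricts to the given metrics on $A$ and $B$.
\end{claim}
\begin{proof}
Consider the bridges at $(y,z)$ and $(y',z')$. Let $\alpha$ and $\beta$ be the distances between their endpoints in $A$ and in $B$. By Lemma~\ref{lem:glue}, it suffices to show $|\alpha-\beta|\le2r$. Let $j=\ham(z,z')$. The vector $v=\Psi(z)-\Psi(z')$ has at most $2j$ nonzero entries, all equal to $\pm1$.

\noindent\textbf{Case 1:} $j\le\delta^pL$. By the triangle inequality, $|\alpha-\beta|\le\|v\|_Y\le(2j)^{1/p}\le2\delta\tau$.

\noindent\textbf{Case 2:} $j>\delta^pL$. Now $\alpha,\beta\ge d_Z(z,z')\ge\Lambda\tau\delta^{p/2}=3m\tau/\delta$. Adding $v$ changes at most $2L$ of the terms $\rho(\cdot)^p$, each by at most $p(3m)^{p-1}$. Since $L=\tau^p$,
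\[ |\alpha-\beta|\le\frac{|\alpha^p-\beta^p|}{p\min(\alpha,\beta)^{p-1}}\le\frac{2L(3m)^{p-1}}{(3m\tau/\delta)^{p-1}}=2\delta^{p-1}\tau\le2\delta\tau.\qedhere \]
\end{proof}

\subsubsection{The Lower Bound}
Let $z\in Z$ have independent coordinates, with $\Pr[z_b=0]=\frac12$ and $\Pr[z_b=a]=\frac1{2R}$ for $a\in[R]$. For a function $\varphi$ on $Z$, write $\varphi_{b,a}=\E[\varphi(z)\mid z_b=a]$.

\begin{claim}[Few coordinates matter]\label{claim:few}
Every $\varphi:Z\to\ell_p$ satisfies
\[ \sum_{b\in[L]}\sum_{a\in[R]}\|\varphi_{b,a}-\varphi_{b,0}\|^p\le4^pR\,\E\|\varphi(z)\|^p. \]
\end{claim}
\begin{proof}
Both sides are additive over the coordinates of $\ell_p$, so let $\varphi$ be scalar. Consider the operator $\varphi\mapsto(\E[\varphi\mid z_b]-\E\varphi)_{b\in[L]}$. It has norm at most $1$ from $L_2$ to $\ell_2(L_2)$, by orthogonality, and at most $2$ from $L_\infty$ to $\ell_\infty(L_\infty)$. The Riesz--Thorin theorem gives
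\[ \sum_b\Big(\frac12|\varphi_{b,0}-\E\varphi|^p+\frac1{2R}\sum_{a\in[R]}|\varphi_{b,a}-\E\varphi|^p\Big)\le2^p\,\E|\varphi|^p. \]
Now use $|\varphi_{b,a}-\varphi_{b,0}|^p\le2^{p-1}(|\varphi_{b,a}-\E\varphi|^p+|\varphi_{b,0}-\E\varphi|^p)$ and sum.
\end{proof}

\begin{lemma}\label{lem:big}
We have $c_p(X)\ge D$ and $\log|X|\le D^{C(p)}$, where $C(p)$ depends only on $p$.
\end{lemma}
\begin{proof}
The size bound holds because $|X|=2(8m)^n(R+1)^L$ and $m,R,L$ are bounded by polynomials in $D$. Suppose that $X$ embeds into $\ell_p$ with distortion $D$, and let $F_A,F_B$ be the restrictions to the pieces. Define
\[ G(y,z)=F_A(y,z)-F_B(y+\Psi(z),z),\qquad H(y)=\E_zF_B(y+\Psi(z),z). \]
Then $\|G\|\le Dr$. Let $G_{b,a}(y)$ and $H_{b,a}(y)$ be the means of $G(y,z)$ and of $F_B(y+\Psi(z),z)$ conditioned on $z_b=a$. For a function $f$ on $Y$, put $\partial_{b,a}f(y)=f(y+e_{b,a})-f(y)$ and $[f]=(\E_y\|f(y)\|^p)^{1/p}$. The norm $[\cdot]$ is translation invariant. We estimate the three terms of Fact~\ref{fact:xp} for $H$.

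\emph{Unit steps.} Changing one coordinate of $z$ moves distance $\lambda$ in $Z$. Applied to $F_B$ and to $F_A$ respectively, this gives
\begin{align}
\|H_{b,a}(y)-H_{b,0}(y+e_{b,a})\|&\le D\lambda,\label{eq:inB}\\
\|(G_{b,a}+H_{b,a})(y)-(G_{b,0}+H_{b,0})(y)\|&\le D\lambda.\notag
\end{align}
Hence $[\partial_{b,a}H_{b,0}]\le[G_{b,a}-G_{b,0}]+2D\lambda$. The function $H$ is an average of $H_{b,0},\dots,H_{b,R}$. So by \eqref{eq:inB}, it is pointwise within $D\lambda$ of an average of translates of $H_{b,0}$. It follows that
\[ [\partial_{b,a}H]\le[\partial_{b,a}H_{b,0}]+2D\lambda\le[G_{b,a}-G_{b,0}]+4D\lambda. \]
Claim~\ref{claim:few}, applied for each $y$, gives $\sum_{b,a}[G_{b,a}-G_{b,0}]^p\le4^pR(Dr)^p=(4D\delta)^pn$. Since $\lambda\le\delta$,
\[ \Big(\sum_{b\in[L]}\sum_{a\in[R]}[\partial_{b,a}H]^p\Big)^{1/p}\le8D\delta\,n^{1/p}. \]

\emph{Diagonal steps.} The function $H$ is an average of $D$-Lipschitz functions on $Y$, so $\|H(y+\eps)-H(y)\|\le Dn^{1/p}$.

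\emph{Long steps.} We have $\|H(y)-F_B(y,0)\|\le D(\tau+\Lambda\tau)\le2D\Lambda\tau$. By Claim~\ref{claim:big-glue} and \eqref{eq:params},
\[ \|H(y+4m\eps_S)-H(y)\|\ge2mk^{1/p}-4D\Lambda\tau\ge mk^{1/p}. \]

Substitute these bounds into Fact~\ref{fact:xp} and divide by $mk^{1/p}$. Since $k/n=m^{-2}$, we obtain
\[ 1\le C_pD\big(8\delta+m^{2/p-1}\big)\le9C_pD\delta=\tfrac9{10}, \]
a contradiction.
\end{proof}

\subsection{Hashing in Two Bases: $p<2$}\label{sec:small}
In this section $1\le p<2$, and $\gamma,\gamma'$ are independent standard Gaussian vectors in $\R^n$.

\subsubsection{The Hashed Norm}
Hash the $n$ coordinates independently and uniformly into $g$ buckets, and let $\xi_i$ indicate that coordinate $i$ lands in the first bucket. Define
\[ \|x\|_*=\Big(\E\Big(g\sum_i\xi_ix_i^2\Big)^{p/2}\Big)^{1/p}. \]
This is the norm of a subspace of $L_p(\ell_2)$, so its finite subsets are isometric to subsets of $\ell_p$.

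\begin{claim}[Two regimes]\label{claim:hash}
We have $\|e_i\|_*=g^{1/2-1/p}$. For every $x\in\R^n$,
\[ |x|_2-\sqrt g\,|x|_\infty\le\|x\|_*\le|x|_2. \]
\end{claim}
\begin{proof}
The first statement follows from $\Pr[\xi_i=1]=1/g$. For $x\neq0$, let $V=g\sum_i\xi_ix_i^2$. Then $\E V=|x|_2^2$, and the upper bound is Jensen's inequality. Also $\Var V\le g\sum_ix_i^4\le g|x|_\infty^2|x|_2^2$. Since $|\sqrt V-|x|_2|\le|V-\E V|/|x|_2$, the variable $\sqrt V-|x|_2$ has $L_2$ norm at most $\sqrt g|x|_\infty$. Its $L_p$ norm is no larger, which gives the lower bound.
\end{proof}

Thus hashing nearly forgets the coordinate system on spread-out vectors, while coordinate steps become cheap. For the second coordinate system we use Kashin's theorem.

\begin{fact}[\cite{Kas77}]\label{fact:kashin}
There is an absolute constant $C_0$ such that for every $n$, some orthogonal $n\times n$ matrix $U$ satisfies $|v|_2\le C_0n^{-1/2}(|v|_1+|Uv|_1)$ for all $v\in\R^n$.
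\end{fact}

Fix such a $U$. Since $|Uv|_1\le|Uw|_1+\sqrt n|v-w|_2$, all $v,w\in\R^n$ satisfy
\begin{equation}\label{eq:kashin}
|v|_2\le C_0|v-w|_2+C_0n^{-1/2}\big(|v|_1+|Uw|_1\big).
\end{equation}

\subsubsection{A Poincar\'e Inequality for Two Bases}
We show that if two functions are close, and their gradients are small in the two respective bases, then they are nearly constant. The proof passes to the binary variables $\one[f>s]$, for which disagreement probability and variance are the same thing up to a factor of $2$. Functions written without an argument are evaluated at $\gamma$.

\begin{lemma}[Scalar inequality]\label{lem:scalar}
For bounded Lipschitz functions $f,h:\R^n\to\R$,
\[ \E|f(\gamma)-f(\gamma')|\lesssim\E|f-h|+n^{-1/2}\,\E\big(|\nabla f|_1+|U\nabla h|_1\big). \]
\end{lemma}
\begin{proof}
First suppose that $f$ and $h$ take values in $[0,1]$. Let $P_tf(x)=\E f(e^{-t}x+\sqrt{1-e^{-2t}}\,\gamma)$ be the Ornstein--Uhlenbeck semigroup. We use three standard facts (see \cite{BGL14}):
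\[ \Var f=2\int_0^\infty\E|\nabla P_tf|_2^2\,dt,\qquad\nabla P_tf=e^{-t}P_t\nabla f,\qquad|\nabla P_tf|_2\le\frac{e^{-t}}{\sqrt{1-e^{-2t}}}. \]
The first two hold for all Lipschitz functions. The third follows from Gaussian integration by parts and $|f|\le1$.

Apply \eqref{eq:kashin} to $v=\nabla P_tf(x)$ and $w=\nabla P_th(x)$, and multiply by $|v|_2$. Using $C_0|v|_2|v-w|_2\le\frac12|v|_2^2+\frac12C_0^2|v-w|_2^2$, we get
\[ |v|_2^2\le C_0^2|v-w|_2^2+2C_0n^{-1/2}\,|v|_2\big(|v|_1+|Uw|_1\big). \]
Bound the factor $|v|_2$ on the right by the third fact. By the second fact and the invariance of Gaussian measure under $P_t$, the mean of $|v|_1+|Uw|_1$ is at most $e^{-t}\E(|\nabla f|_1+|U\nabla h|_1)$. Integrate over $t$, noting that $\int_0^\infty e^{-2t}(1-e^{-2t})^{-1/2}dt=1$. This gives
\begin{equation}\label{eq:var}
\Var f\le C_0^2\,\E(f-h)^2+4C_0n^{-1/2}\,\E\big(|\nabla f|_1+|U\nabla h|_1\big).
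\end{equation}

For general $f$ and $h$, fix $\eta>0$ and let $\phi(u)=\min(1,\max(0,u/\eta))$. Apply \eqref{eq:var} to $f_s=\phi(f-s)$ and $h_s=\phi(h-s)$, and integrate over $s\in\R$. Almost everywhere in $\R^n$,
\[ \int(f_s-h_s)^2\,ds\le\int|f_s-h_s|\,ds=|f-h|,\qquad\int|\nabla f_s|_1\,ds=|\nabla f|_1,\qquad\int|U\nabla h_s|_1\,ds=|U\nabla h|_1. \]
As $\eta\to0$, the variance of $f_s$ tends to half the probability that $\one[f(\gamma)>s]$ and $\one[f(\gamma')>s]$ disagree. The integral of this probability over $s$ is $\E|f(\gamma)-f(\gamma')|$. Fatou's lemma completes the proof.
\end{proof}

\begin{restatable}[Vector inequality]{lemma}{lemvector}\label{lem:vector}
Let $1\le p<2$, and let $F_A,F_B:\R^n\to\ell_p^k$ be bounded and Lipschitz. Suppose that all their partial derivatives have norm at most $M$ almost everywhere. Then
\[ \big(\E\|F_A(\gamma)-F_A(\gamma')\|^p\big)^{1/p}\lesssim\big(\E\|F_A(\gamma)-F_B(U\gamma)\|^p\big)^{1/p}+M\sqrt n. \]
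\end{restatable}

This follows from Lemma~\ref{lem:scalar} by the standard device of taking $p$th powers, as in \cite{Mat97}. The proof is in Appendix~\ref{app:vector}.

\subsubsection{The Construction and the Lower Bound}
Let $n\ge3$ and $g=\lceil(n/\log n)^{p/2}\rceil$. Let $\Gamma$ be the grid of spacing $1/n$ in $[-n,n]^n$. The pieces $A$ and $B$ are two copies of $(\Gamma,\|\cdot\|_*)$. Join every $a\in A$ to every $b\in B$ by a bridge of length
\[ r(a,b)=1+|Ua-b|_2+\sqrt g\,\big(|a|_\infty+|b|_\infty\big), \]
and call the glued space $X$. Here the cap varies from point to point.

\begin{claim}[No shortcuts]\label{claim:small-glue}
The metric of $X$ restricts to the given metrics on $A$ and $B$.
\end{claim}
\begin{proof}
By Claim~\ref{claim:hash} and the orthogonality of $U$,
\begin{align*}
\|a-a'\|_*\le|Ua-Ua'|_2&\le|b-b'|_2+|Ua-b|_2+|Ua'-b'|_2\\
&\le\|b-b'\|_*+r(a,b)+r(a',b').
\end{align*}
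The same holds with the pieces exchanged. Apply Lemma~\ref{lem:glue} with $C=1$.
\end{proof}

\begin{lemma}\label{lem:small}
We have $c_p(X)\gtrsim(n/\log n)^{(2-p)/4}$ and $\log|X|=O(n\log n)$.
\end{lemma}
\begin{proof}
The size bound holds because $|X|=2(2n^2+1)^n$. Let $\Phi:X\to\ell_p^k$ have distortion $D$, with restrictions $\Phi_A$ and $\Phi_B$.

For $x\in\R^n$, define a random point $\langle x\rangle\in\Gamma$ as follows. Clip each coordinate to $[-n,n]$, and round the coordinates independently to adjacent grid values, preserving their means. Put $F_A(x)=\E\,\Phi_A(\langle x\rangle)$ and $F_B(x)=\E\,\Phi_B(\langle x\rangle)$. These maps are bounded, continuous and piecewise multilinear. Each partial derivative is either zero or $n$ times an average of differences across grid edges. So Lemma~\ref{lem:vector} applies with
\[ M=D\|e_i\|_*=Dg^{1/2-1/p}. \]

Since $\max(|t|-n,0)\le t^2/n$, every outcome of the rounding satisfies
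\[ |\langle x\rangle-x|_2\le1+|x|_2^2/n,\qquad|\langle x\rangle|_\infty\le1+|x|_\infty. \]
Define $w(x)=|x|_2^2/n+\sqrt g\,(1+|x|_\infty+|Ux|_\infty)$. Both $\gamma$ and $U\gamma$ are standard Gaussian, so $(\E w(\gamma)^2)^{1/2}\lesssim\sqrt{g\log n}$.

\emph{The two maps are close.} For all outcomes, $r(\langle x\rangle,\langle Ux\rangle)\le5w(x)$. Hence $\|F_A(x)-F_B(Ux)\|\le5Dw(x)$.

\emph{Typical pairs are far apart.} Let $a,a'$ be outcomes of $\langle x\rangle,\langle x'\rangle$. Any two outcomes of $\langle x\rangle$ are at Euclidean distance at most $1$, so $\|F_A(x)-\Phi_A(a)\|\le D$, and likewise for $x'$. By Claims~\ref{claim:small-glue} and \ref{claim:hash},
\[ \|F_A(x)-F_A(x')\|\ge\|a-a'\|_*-2D\ge|x-x'|_2-2w(x)-2w(x')-2D. \]

Since $\E|\gamma-\gamma'|_2\gtrsim\sqrt n$, Lemma~\ref{lem:vector} now gives
\[ \sqrt n\lesssim D\big(\sqrt{g\log n}+g^{1/2-1/p}\sqrt n\big). \]
By the choice of $g$, both terms in parentheses are $O\big(\sqrt n\,(n/\log n)^{-(2-p)/4}\big)$.
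\end{proof}

\thmmain*
\begin{proof}
For $p>2$, use Claim~\ref{claim:big-glue} and Lemma~\ref{lem:big}, and let $D\to\infty$. For $p<2$, use Claim~\ref{claim:small-glue} and Lemma~\ref{lem:small}, and let $n\to\infty$. In the second case any $c<(2-p)/4$ works.
\end{proof}

\section{General Banach Spaces}
Lemma~\ref{lem:shear} does not need exact copies of $\ell_p$. We show that any failure of type $2$ or cotype $2$ supplies the two regimes in \eqref{eq:regimes}, once a few bad sets of coordinates are discarded.

\thmhilbert*
\begin{proof}
Let $W=L_2(E)$. If $E$ is isomorphic to a Hilbert space, then so is $W$. In this case we use the theorem of \cite{MM16}: pieces with Euclidean distortions $D_A$ and $D_B$ have a union with Euclidean distortion $O(D_AD_B)$.

Now suppose that $E$ is not isomorphic to a Hilbert space, so neither is $W$. Fix $D\ge1$ and $\lambda=1/(16D)$. We will find $X=A\cup B$ with $c_W(A),c_W(B)\le2$ and $c_W(X)\ge D$.

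For nonzero $x_1,\dots,x_n\in W$, define two sign-invariant norms on $\R^n$:
\[ \mathcal R(a)=\Big(\E\Big\|\sum_i\eps_ia_ix_i\Big\|^2\Big)^{1/2},\qquad\mathcal H(a)=\Big(\sum_ia_i^2\|x_i\|^2\Big)^{1/2}. \]
They agree on coordinate vectors. Abbreviate $\mathcal R(S)=\mathcal R(\one_S)$ and $\mathcal H(S)=\mathcal H(\one_S)$. The space $W$ contains $\ell_2$ and every $\ell_2^j(W)$ isometrically. Hence any $\ell_2$-sum of multiples of $\mathcal R$ and $\mathcal H$ is isometric to a subspace of $W$, and the pieces that Lemma~\ref{lem:shear} builds from these norms have $c_W\le2$.

By Fact~\ref{fact:banach}(d), one of the following cases occurs. In each we take nearly extremal vectors. If some of them vanish we drop them, which is harmless because $C_W(n)$ and $T_W(n)$ are nondecreasing.

\medskip\noindent\textbf{Case 1:} $C_W(n)$ is unbounded. Put $\delta=1/(40DK_W)$ and $r=\delta/C_W(n)$. Choose the vectors so that $\mathcal H([n])=1$ and $\mathcal R([n])\le2/C_W(n)$. Call $S$ \emph{bad} if $\mathcal R(S)>\lambda\mathcal H(S)+r$. Let $S_1,\dots,S_t$ be a maximal family of disjoint bad sets, and let $I$ be the complement of their union. No subset of $I$ is bad.

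By Fact~\ref{fact:banach}(b), $W$ has some cotype $q<\infty$ with a constant $C_q$, and so does its subspace $(\R^n,\mathcal R)$. Apply this to $\one_{S_1},\dots,\one_{S_t}$. By sign-invariance and monotonicity,
\[ t^{1/q}r\le C_q\mathcal R([n])\le2C_q/C_W(n). \]
So $t\le(2C_q/\delta)^q$, a bound independent of $n$. Each bad set has $\mathcal H(S_j)\le\mathcal R([n])/\lambda$, which tends to $0$ as $n\to\infty$. Therefore $\mathcal H(I)\ge1/2$ for large $n$.

Apply Lemma~\ref{lem:shear} on $\R^I$ with $\|\cdot\|_Y=\mathcal R$ and $\|\cdot\|_Z=\lambda\mathcal H$. An embedding of distortion $D$ would give $\frac12\le\mathcal H(I)\le16DK_W\delta=\frac25$, which is false.

\medskip\noindent\textbf{Case 2:} $C_W(n)\le C$ for all $n$, and $T_W(n)$ is unbounded. Put $r=1/(40DK_WC)$. Choose the vectors so that $\mathcal H([n])=1$ and $\mathcal R([n])\ge\frac34T_W(n)$. This time call $S$ \emph{bad} if $\mathcal H(S)>\lambda\mathcal R(S)+r$, and define $S_1,\dots,S_t$ and $I$ as before.

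Since $\sum_j\mathcal H(S_j)^2\le1$, we have $t\le r^{-2}$. Each bad set has $\mathcal R(S_j)\le1/\lambda$. So for large $n$,
\[ T_W(n)\,\mathcal H(I)\ge\mathcal R(I)\ge\tfrac34T_W(n)-r^{-2}/\lambda\ge\tfrac12T_W(n), \]
and again $\mathcal H(I)\ge1/2$.

Apply Lemma~\ref{lem:shear} on $\R^I$ with $\|\cdot\|_Y=\mathcal H$ and $\|\cdot\|_Z=\lambda\mathcal R$. An embedding of distortion $D$ would give $\frac12\le16DK_WCr=\frac25$, which is false.
\end{proof}

\section{Discussion and Open Problems}

\subsection{Unions of Two $\ell_p$ Metrics}
Theorem~\ref{thm:main} shows that the worst distortion is polylogarithmic, but it does not determine the exponent. We made no attempt to optimize the parameters for $p>2$.

\begin{openproblem}
What is the largest possible value of $c_p(X)$, for an $N$-point union of two isometric subsets of $\ell_p$?
\end{openproblem}

\subsection{General Banach Spaces}
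Spaces without finite cotype contain every finite metric almost isometrically, so they have the union property. Among spaces of nontrivial type, Corollary~\ref{cor:exponents} leaves only those whose type and cotype exponents both equal $2$. Our proof of Theorem~\ref{thm:hilbert} needs random-sign averages to embed back into the target, and Lemma~\ref{lem:shear} needs nontrivial type.

\begin{openproblem}
Is there a Banach space of finite cotype that has the union property and is not isomorphic to a Hilbert space? In particular, does the trace class $S_1$ fail the union property?
\end{openproblem}

\appendix
\section{From Scalar to $\ell_p$-Valued Functions}\label{app:vector}

\lemvector*
\begin{proof}
Write $\|\cdot\|_{L_p}$ for the $L_p$ norm under Gaussian measure. For bounded Lipschitz $f,h:\R^n\to\R$, put
\[ Q=\|f-h\|_{L_p}+n^{-1/2}\big\||\nabla f|_1+|U\nabla h|_1\big\|_{L_p}. \]
We first show that $\|f(\gamma)-f(\gamma')\|_{L_p}\lesssim Q$. Subtract the same constant from $f$ and $h$ so that $0$ is a median of $f$. It then suffices to show $\|f\|_{L_p}\lesssim Q$, and we may assume $Q\le\|f\|_{L_p}$. This gives $\||f|+|h|\|_{L_p}\le3\|f\|_{L_p}$.

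Let $\psi(u)=|u|^p\operatorname{sign}(u)$. Then $0$ is a median of $\psi(f)$. A median minimizes the mean absolute deviation, so
\[ \|f\|_{L_p}^p=\E|\psi(f)|\le\E|\psi(f(\gamma))-\psi(f(\gamma'))|. \]
Apply Lemma~\ref{lem:scalar} to $\psi(f)$ and $\psi(h)$. Between the values $f(x)$ and $h(x)$, the derivative of $\psi$ is at most $2(|f(x)|+|h(x)|)^{p-1}$. By the chain rule and H\"older's inequality,
\[ \|f\|_{L_p}^p\lesssim\big\||f|+|h|\big\|_{L_p}^{p-1}\,Q\lesssim\|f\|_{L_p}^{p-1}\,Q. \]
Hence $\|f\|_{L_p}\lesssim Q$. Since $|v|_1\le n^{1-1/p}|v|_p$, we conclude that
\[ \E|f(\gamma)-f(\gamma')|^p\lesssim\E|f-h|^p+n^{p/2-1}\,\E\big(|\nabla f|_p^p+|U\nabla h|_p^p\big). \]

Now let $f$ be the $j$th coordinate of $F_A$, and let $h(x)$ be the $j$th coordinate of $F_B(Ux)$. Then $U\nabla h(x)$ is the gradient of the $j$th coordinate of $F_B$, evaluated at $Ux$. Summing over $j\in[k]$, the last term becomes
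\[ n^{p/2-1}\sum_{i=1}^n\E\big(\|\partial_iF_A(\gamma)\|^p+\|(\partial_iF_B)(U\gamma)\|^p\big)\le2n^{p/2}M^p. \]
Taking $p$th roots proves the lemma.
\end{proof}

\end{document}
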